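\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Map}{\operatorname{Map}}

\begin{document}

\title{Milnor operations and topological obstructions to stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Artin--Mumford obstruction to an infinite family of stable birational invariants that depend only on the homotopy type, and we determine all the Steenrod operations that vanish on rational varieties. We then construct unirational varieties with trivial Brauer group, no smooth projective model of which is homotopy equivalent to a stably rational variety.
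\end{abstract}
\maketitle

\centerline{\bf Table of contents}
\vskip .2cm
1. Introduction
\vskip .2cm
2. Basic properties of the invariants
\vskip .2cm
3. Extending classes from the Borel construction
\vskip .2cm
4. Non-vanishing of the invariants: two constructions
\vskip .2cm
5. Appendix: Comparison with unramified cohomology
\vskip .5cm

\section{\bf Introduction}

Artin and Mumford \cite{AM} observed that the torsion subgroup of $H^3(X;\Z)$ is a stable birational invariant of a smooth projective complex variety $X$, and they found unirational varieties for which it is non-zero. For unirational $X$ this subgroup is the Brauer group. The obstruction is \emph{topological}: it rules out stable rationality for every smooth projective variety with the homotopy type of $X$. This paper answers the following question.
\vskip .1cm
\emph{Is the Artin--Mumford invariant the only way in which the homotopy type of a unirational variety can obstruct stable rationality?}
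\vskip .1cm \noindent
The answer is no. There are such obstructions in every degree and at every prime, given by products of Milnor operations, and no other Steenrod operation on mod $p$ classes gives one (Theorem~\ref{main}). They are non-zero on explicit unirational varieties with trivial Brauer group (Theorem~\ref{unirational}). A second construction shows that the mod $p$ obstructions in a given degree need not be accompanied by any in lower degree (Theorem~\ref{rc}).
\vskip .2cm
Stably irrational unirational varieties with trivial Brauer group were first found by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, using unramified cohomology. See \cite{Pe}, \cite{As} and \cite{Sch} for further examples, and \cite{CTV} for the relation with the integral Hodge conjecture. Recently Ershov \cite{Er} enlarged the Brauer group by means of connective K-theory. All of these invariants are defined by restriction to Zariski open subsets, so their non-vanishing does not by itself constrain the homotopy type. In fact a stably irrational variety can be a deformation of a rational one \cite{HPT}.
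\vskip .1cm
The use of Milnor operations has a long history in this subject. Our invariant of $H^4(X;\Z)$ is the obstruction of Atiyah and Hirzebruch \cite{AH} to algebraicity, and the failure of the integral Hodge conjecture in that degree is known to be birationally invariant \cite{SV}. Tezuka and Yagita \cite{TY}, following Voevodsky, use products of Milnor operations to show that a class survives at the generic point: see the Appendix. Steenrod operations are applied to images of Gysin maps in \cite{BO} and \cite{Ya}. Birational invariance is a short step from these ideas. The main new points here are the classification in Theorem~\ref{main}(iv) and the two constructions in section~\ref{examples}.
\vskip .2cm
{\it Conventions on varieties}.
\begin{enumerate}
\item All varieties are defined over $\C$, and cohomology is singular cohomology of the complex points.
\item A \emph{model} of a variety is a smooth connected projective variety birational to it.
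\end{enumerate}
\vskip .1cm
{\it Conventions on the Steenrod algebra}. We fix a prime $p$.
\begin{enumerate}
\item $Q_0=\beta, Q_1, Q_2,\dots$ are the Milnor operations \cite{Mi}. They are anticommuting derivations of square zero, and $Q_i$ has degree $2p^i-1$. For a finite set $E=\{e_1<\dots<e_k\}$ of non-negative integers we put $Q_E=Q_{e_1}\cdots Q_{e_k}$. An integral class is reduced mod $p$ before an operation is applied to it.
\item The Milnor basis consists of the elements $Q_EP^S$, where $S=(s_1,s_2,\dots)$. Up to sign it is dual to the basis of monomials $\tau^E\xi^S$. For $p=2$ this is to be read with $P^S=Sq(2s_1,2s_2,\dots)$, $\tau_i=\zeta_{i+1}$ and $\xi_i=\zeta_i^2$, where the $\zeta_i$ are Milnor's generators of the dual Steenrod algebra.
\item The \emph{excess} of $Q_EP^S$ is $|E|+2|S|$, where $|S|=\sum s_i$. A Milnor basis element of excess greater than $n$ vanishes on $H^n(K;\F_p)$ for every space $K$: see \cite{Kr}.
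\end{enumerate}

\section{\bf Basic properties of the invariants}

\begin{definition}\label{def.inv}
Let $R$ denote $\F_p$ or $\Z$. We call a finite set $E$ of non-negative integers \emph{large for $(R,n)$} in either of the following cases:
\begin{enumerate}[\rm(a)]
\item $R=\F_p$, $n\ge 1$ and $|E|\ge n-1$;
\item $R=\Z$, $n\ge 4$ and $|E|\ge n-3$.
\end{enumerate}
For such an $E$ and a smooth projective variety $X$ we put
\[ M^n_E(X;R)=Q_E\bigl(H^n(X;R)\bigr)\subseteq H^*(X;\F_p). \]
\end{definition}

For example, the dimension of $M^2_{\{0\}}(X;\F_p)$ is the number of summands $\Z/p$ in the Artin--Mumford group.

\begin{theorem}\label{main}
Let $E$ be large for $(R,n)$, and let $X$ be a smooth connected projective variety.
\begin{enumerate}[\rm(i)]
\item The group $M^n_E(X;R)$ depends only on the homotopy type of $X$.
\item It is a stable birational invariant of $X$.
\item It is zero if $X$ has an integral decomposition of the diagonal. In particular it is zero if $X$ is stably rational or retract rational.
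\item Let $m\ge 2$ and let $\theta$ be a homogeneous element of the mod $p$ Steenrod algebra. Then $\theta$ vanishes on $H^m(X;\F_p)$ for every smooth projective rational $X$ if and only if $\theta$ is a linear combination of Milnor basis elements of excess greater than $m$ and of operations $Q_F$ with $|F|\in\{m-1,m\}$.
\end{enumerate}
\end{theorem}

We will deduce the theorem from four propositions. The first two show that $Q_E$ kills every class pushed forward from a smooth variety of smaller dimension. The other two supply enough classes on rational varieties.

\begin{proposition}[Instability]\label{instability}
Let $K$ be a space and $w\in H^k(K;R)$. Then $Q_Ew=0$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $R=\F_p$ and $|E|>k$;
\item $R=\Z$, $E$ is non-empty and $|E|\ge k-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The excess of $Q_E$ is $|E|$, which proves (i). In (ii) we have $Q_0w=0$, so we may assume $0\notin E$. Choose $e\in E$, and let $S$ be the sequence whose only non-zero term is $s_e=1$. Milnor's product formula gives $Q_e=P^SQ_0-Q_0P^S$. With $E'=(E\setminus\{e\})\cup\{0\}$ we obtain
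\[ Q_Ew=\pm\, Q_{E'}P^Sw. \]
The operation on the right has excess $|E|+2>k$.
\end{proof}

\begin{proposition}[Vanishing on Gysin images]\label{gysin}
Let $f:Z\to X$ be a morphism of smooth connected projective varieties with $c=\dim X-\dim Z\ge 1$. If $E$ is large for $(R,n)$, then $Q_E(f_*w)=0$ for every $w\in H^{n-2c}(Z;R)$.
\end{proposition}

\begin{proof}
The Thom space of the universal complex vector bundle of any rank has no odd cohomology. Hence each $Q_i$ kills the Thom class of a complex vector bundle and, being a derivation, commutes with the Thom isomorphism. Factor $f$ as a closed embedding $Z\to X\times\PP^N$ followed by the projection. The Gysin map of the embedding is a Thom isomorphism followed by a pull-back. The Gysin map of the projection takes the coefficient of the $N$-th power of the hyperplane class, which is killed by $Q_i$. Therefore $Q_Ef_*w=f_*Q_Ew$.

For $R=\F_p$ we have $|E|\ge n-1>n-2c$. For $R=\Z$ we have $|E|\ge n-3\ge\max(1,n-2c-1)$. In both cases $Q_Ew=0$ by Proposition~\ref{instability}.
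\end{proof}

In the next statement $x_1,\dots,x_a$ are the standard classes of degree one on $B(\Z/p)^a$, we put $y_j=\beta x_j$, and $t_1,\dots,t_b$ are the standard classes of degree two on $(\C\PP^\infty)^b$.

\begin{proposition}[Detecting operations]\label{detect}
Suppose that $Q_EP^S$ has excess at most $m$ and occurs with non-zero coefficient in $\theta$. Let $a$ be the one of the two integers $|E|$, $|E|+1$ that is congruent to $m$ mod $2$, and put $b=(m-a)/2$. Then
\[ \theta(x_1\cdots x_a\,t_1\cdots t_b)\ne 0 \quad\text{in } H^*\bigl(B(\Z/p)^a\times(\C\PP^\infty)^b;\F_p\bigr). \]
\end{proposition}

\begin{proof}
Milnor's coaction $\lambda$ is multiplicative and satisfies
\[ \lambda(x_j)=x_j\otimes 1+\sum_{i\ge0}y_j^{p^i}\otimes\tau_i,\qquad \lambda(t_j)=\sum_{i\ge 0}t_j^{p^i}\otimes\xi_i,\qquad \xi_0=1. \]
Since $|S|\le b$, we may write $\xi^S=\xi_{i_1}\cdots\xi_{i_b}$ with all $i_j\ge0$. Let $E=\{e_1,\dots,e_k\}$ and consider the monomial
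\[ y_1^{p^{e_1}}\cdots y_k^{p^{e_k}}\;x_{k+1}\cdots x_a\;t_1^{p^{i_1}}\cdots t_b^{p^{i_b}}. \]
It arises from exactly one term in the expansion of $\lambda(x_1\cdots x_at_1\cdots t_b)$, and its coefficient there is $\pm\tau^E\xi^S$. Its coefficient in $\theta(x_1\cdots x_at_1\cdots t_b)$ is therefore $\pm\langle\theta,\tau^E\xi^S\rangle\neq0$.
\end{proof}

\begin{proposition}[Divisors in rational varieties]\label{divisors}
Let $Z$ be a smooth connected projective variety of dimension $d\ge2$ and let $L$ be a line bundle on $Z$. Then there are a smooth projective rational variety $X$, a smooth divisor $D\subset X$ and a birational morphism $f:D\to Z$ such that $c_1(N_{D/X})\equiv f^*c_1(L)$ mod $p$.
\end{proposition}

\begin{proof}
The variety $Z$ is birational to a hypersurface in $\PP^{d+1}$. An embedded resolution gives a smooth divisor birational to $Z$ in a smooth projective rational variety. We resolve the rational map from this divisor to $Z$ by blowing up smooth centers, and we blow up the ambient variety along the same centers. This produces a smooth divisor $D$ in a smooth projective rational $X'$, and a birational morphism $f:D\to Z$.

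Let $A$ be an ample line bundle on $D$. For large $k$ there is a smooth divisor $C\subset D$ in the linear system of $N_{D/X'}\otimes f^*L^{-1}\otimes A^{pk}$. Let $X$ be the blow-up of $X'$ along $C$. The strict transform of $D$ is isomorphic to $D$, and its normal bundle is $N_{D/X'}(-C)\cong f^*L\otimes A^{-pk}$.
\end{proof}

\subsection{\bf Proof of Theorem~\ref{main}}
Statement (i) is clear from the definition.
\vskip .1cm
For (ii), the weak factorization theorem \cite{AKMW} reduces us to a morphism $\pi:X'\to X$ that is either the blow-up of a smooth connected center or the projection $X\times\PP^1\to X$. Let $j:D\to X'$ be the inclusion of the exceptional divisor in the first case and of $X\times\{0\}$ in the second. In both cases $\pi^*$ is injective on mod $p$ cohomology and
\[ H^n(X';R)=\pi^*H^n(X;R)+j_*H^{n-2}(D;R). \]
By Proposition~\ref{gysin}, $\pi^*$ maps $M^n_E(X;R)$ isomorphically onto $M^n_E(X';R)$.
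\vskip .1cm
In (iii) the hypothesis is that the diagonal is rationally equivalent to $X\times\{x\}+\sum n_kZ_k$, where each $Z_k$ is a subvariety of $X\times X$ whose first projection is a proper subvariety $D_k$ of $X$. This holds for retract rational varieties by \cite[section 1]{CTP}. Choose resolutions fitting into morphisms $\widetilde Z_k\to\widetilde D_k\to X$. Let a cycle $\Gamma$ act by $u\mapsto pr_{1*}([\Gamma]\cdot pr_2^*u)$. The diagonal acts as the identity, $X\times\{x\}$ acts as zero in positive degrees, and the action of $Z_k$ factors through the Gysin map of $\widetilde D_k\to X$. So every class in $H^n(X;R)$ is a sum of classes to which Proposition~\ref{gysin} applies.
\vskip .1cm
The operations listed in (iv) vanish on rational varieties by (iii). Conversely, suppose that $\theta$ is not a linear combination of them. A basis element $Q_FP^S$ of excess at most $m$ with $|F|\ge m-1$ has $S=0$. Hence $\theta$ involves some $Q_FP^S$ of excess at most $m$ with $|F|\le m-2$. The corresponding integers in Proposition~\ref{detect} satisfy $a\le m-2$, so $b\ge1$.

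By the Godeaux--Serre construction \cite[Proposition 6.6]{AH}, for every $N$ there is a smooth projective $Z_0$ with a map to $B(\Z/p)^a$ that is injective on cohomology in degrees less than $N$. Take $N$ large and $Z=Z_0\times(\PP^N)^b$. Then the class $w=x_1\cdots x_at_1\cdots t_b$ on $Z$ satisfies $\theta w\neq0$. Apply Proposition~\ref{divisors} to the line bundle with first Chern class $t_b$, let $j:D\to X$ be the inclusion, and put
\[ u=j_*f^*(x_1\cdots x_at_1\cdots t_{b-1})\in H^m(X;\F_p). \]
The self-intersection formula gives $j^*u=f^*w$. The map $f^*$ is injective because $f$ has degree one. Therefore $j^*\theta u=f^*\theta w\ne0$. \qed

\section{\bf Extending classes from the Borel construction}

If a finite group $G$ acts on $Y$, we write $H^*_G(Y)$ for the cohomology of the Borel construction $EG\times_GY$. When the action is free this is the cohomology of $Y/G$. Large products of Milnor operations are non-zero on the classifying spaces of elementary abelian groups. The difficulty is to carry the relevant classes to a \emph{projective} model of a quotient, since a cyclic group acting on a smooth projective rationally connected variety always has fixed points. This section gives a condition under which that can be done.

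\begin{definition}\label{def.thin}
Let $V$ be an elementary abelian $p$-group of rank at least two acting on a smooth connected projective variety $Y$. We call the action \emph{thin} if $vF\neq F$ whenever $I\subset V$ has order $p$, $F$ is a connected component of $Y^I$, and $v\in V\setminus I$.
\end{definition}

For a thin action every stabilizer has order at most $p$. The non-free locus $\Sigma$ is then the disjoint union of the components $F$ of the various $Y^I$, and the setwise stabilizer of such an $F$ is $I$.

\begin{proposition}[Extension]\label{extension}
Suppose that $V$ acts thinly on $Y$. Put $U=(Y\setminus\Sigma)/V$, and let $X\to Y/V$ be a projective resolution that is an isomorphism over $U$. Let $w\in H^n(BV;R)$ with $n\ge1$. Assume that $n$ is even, or that $w$ restricts to zero on every subgroup of order $p$. Then the image $w_U$ of $w$ in $H^n(U;R)$ is the restriction of a class on $X$.
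\end{proposition}

\begin{proof}
Using an invariant metric, choose pairwise disjoint open neighborhoods $N_F$ of the components of $\Sigma$, in the classical topology, with $vN_F=N_{vF}$. The image of $N_F$ in $Y/V$ is $N_F/I$. Let $N'_F$ be its preimage in $X$.

Over $N'_F\cap U=(N_F\setminus F)/I$, the $V$-cover $Y\setminus\Sigma\to U$ is induced from an $I$-cover. So the restriction of $w_U$ to this set is pulled back from $w|_I\in H^n(BI;R)$. Let $\chi$ be a character of $V$ that is non-trivial on $I$. By hypothesis $w|_I$ is zero or a multiple of $c_1(\chi)^{n/2}$. The line bundle on $U$ defined by $\chi$ is algebraic, so it extends to the smooth variety $X$. Hence the restriction of $w_U$ to $N'_F\cap U$ extends to $N'_F$.

As $F$ runs over representatives of the $V$-orbits of components, the sets $N'_F$ are disjoint, and together with $U$ they cover $X$. The Mayer--Vietoris sequence gives the required class.
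\end{proof}

For the rest of the paper we put $\delta(m)=2(1+p+\dots+p^{m-1})$.

\begin{proposition}[A criterion for non-vanishing]\label{criterion}
Let $m\ge3$ and let $G=V\rtimes H$, where $V$ is an elementary abelian $p$-group and $H$ has order prime to $p$. Assume that the $H$-module $V$ has a quotient $V_0$ of rank $m$ on which $H$ acts with determinant one. Let $G$ act on a smooth connected projective variety $Y$ so that the following hold:
\begin{enumerate}[\rm(a)]
\item the action of $V$ is thin;
\item the map $H^*(BV;\F_p)\to H^*_V(Y;\F_p)$ is injective in degree $\delta(m)$;
\item the set of points with non-trivial stabilizer in $G$ has codimension greater than $\delta(m)$.
\end{enumerate}
Then for every model $X$ of $Y/G$ the operation $Q_1\cdots Q_{m-1}$ is non-zero on $H^{m+1}(X;\Z)$. If $p$ is odd or $m$ is even, then also $Q_0Q_1\cdots Q_{m-1}$ is non-zero on $H^m(X;\F_p)$.
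\end{proposition}

\begin{proof}
Let $x_1,\dots,x_m\in H^1(BV;\F_p)$ be a basis of the dual of $V_0$, and put $y_j=\beta x_j$. We have $Q_ix_j=y_j^{p^i}$ and $Q_iy_j=0$. Hence
\[ Q_0\cdots Q_{m-1}(x_1\cdots x_m)=\pm\Delta,\qquad \Delta=\det\bigl(y_j^{p^{i-1}}\bigr)_{1\le i,j\le m}. \]
The class $\Delta$ is non-zero of degree $\delta(m)$. A linear substitution multiplies it by its determinant, so $\Delta$ is $H$-invariant.

For the first assertion, let $w\in H^{m+1}(BV;\Z)$ be the integral Bockstein of $x_1\cdots x_m$, and let $E=\{1,\dots,m-1\}$. For the second, let $w=x_1\cdots x_m$ and $E=\{0,\dots,m-1\}$. In both cases $Q_Ew=\pm\Delta$, and $w$ satisfies the hypothesis of Proposition~\ref{extension}. Indeed, a cyclic group has no odd integral cohomology, and for odd $p$ the product of two classes of degree one on $B\Z/p$ is zero. So $w_U$ extends to a class $w_1$ on a resolution $X_1$ of $Y/V$.

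By Theorem~\ref{main}(ii) it suffices to treat one model of $Y/G$. Let $Y^0$ be the open set on which $G$ acts freely, and let $X\to Y/G$ be a resolution that is an isomorphism over $Y^0/G$. After blowing up $X_1$ outside $Y^0/V$ and pulling back $w_1$, we may assume there is a morphism $g:X_1\to X$ covering $Y/V\to Y/G$. Over $Y^0/G$ it is the Galois cover $Y^0/V\to Y^0/G$ with group $H$.

Put $u=g_*w_1$. The pull-back of $u$ to $Y^0/V$ is $\sum_{h\in H}h^*w$. So the pull-back of $Q_Eu$ is $\pm|H|\,\Delta$. By (c), the restriction $H^*_V(Y;\F_p)\to H^*(Y^0/V;\F_p)$ is injective in degree $\delta(m)$. Together with (b), this shows that $Q_Eu\ne0$.
\end{proof}

\section{\bf Non-vanishing of the invariants: two constructions}\label{examples}

Conditions (a) and (b) of Proposition~\ref{criterion} pull in opposite directions. Condition (a) forces all stabilizers in $V$ to be cyclic, so that $H^*(BV)\to H^*_V(Y)$ has a large kernel in high degrees. We give \emph{two different ways} of keeping this kernel out of any prescribed range of degrees.
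\vskip .1cm
$\bullet$ The first takes $V$ of large rank and $Y$ a product of projective spaces.
\vskip .1cm
$\bullet$ The second takes $V$ of rank $m$ and $Y$ a Fano complete intersection of large dimension.
\vskip .1cm \noindent
Both use the same group $H$. Fix $m\ge3$. Let $V_0$ be the additive group of $\F_{p^m}$, and let $H\subset\F_{p^m}^\times$ be the group of elements of norm one, acting on $V_0$ by multiplication. Then $H$ is cyclic of order $1+p+\dots+p^{m-1}$ and acts with determinant one. Its characters on $V_0\otimes\overline{\F}_p$ are $h\mapsto h^{p^i}$ for $0\le i<m$. Since the sum of a non-empty proper subset of these $p^i$ lies strictly between $0$ and $|H|$,
\begin{equation}\label{no.invariants}
(\Lambda^iV_0^*)^H=0\quad\text{for }0<i<m.
\end{equation}

\subsection{\bf Quotients of products of projective spaces}

\begin{theorem}\label{unirational}
For every prime $p$ and every $m\ge3$ there is a smooth projective unirational variety $X$ with the following properties.
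\begin{enumerate}[\rm(i)]
\item $\Br(X)=0$. In particular $H^3(X;\Z)$ is torsion-free.
\item $Q_1\cdots Q_{m-1}$ is non-zero on $H^{m+1}(X;\Z)$.
\item If $p$ is odd or $m$ is even, $Q_0\cdots Q_{m-1}$ is non-zero on $H^m(X;\F_p)$.
\end{enumerate}
\end{theorem}

Let $P=\PP^{p-1}$, with the action of $(\Z/p)^2$ generated by a cyclic permutation of the coordinates and by $\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$, where $\zeta$ is a primitive $p$-th root of unity. For any basis $a,b$ of $(\Z/p)^2$, matrices representing $a$ and $b$ commute up to a primitive $p$-th root of unity. It follows that $a$ has exactly $p$ fixed points in $P$ and that $b$ permutes them cyclically.

Let $V=V_0^{\oplus s}$, of rank $r=ms$, and let $G=V\rtimes H$. For each subgroup $B\subset V$ of rank two, choose an isomorphism $B\cong(\Z/p)^2$. Define
\begin{equation}\label{def.Y}
Y=\prod_B\Map_B(G,P),\qquad \Map_B(G,P)=\{f:G\to P\mid f(bg)=bf(g)\text{ for all }b\in B,\ g\in G\},
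\end{equation}
with $G$ acting by right translation of the argument. Thus $Y$ is a product of copies of $P$ indexed by the $G$-set $\Omega=\coprod_BB\backslash G$. Every orbit of $V$ on $\Omega$ has $p^{r-2}$ elements.

The twisted forms of $Y$ are products of Weil restrictions of Severi--Brauer varieties. The idea of using splitting varieties to remove ramification is taken from \cite{CTO}. The Weil restriction is what keeps the Milnor operations alive, as the next proposition shows. Its proof is the argument behind Borel's localization theorem \cite{Bo}, applied in a range of degrees.

\begin{proposition}\label{properties.Y}
The $G$-variety $Y$ in \eqref{def.Y} has the following properties.
\begin{enumerate}[\rm(i)]
\item The action of $V$ is thin.
\item $H^i(BV;\F_p)\to H^i_V(Y;\F_p)$ is injective for $i\le 2p^{r-2}$.
\item The fixed locus of any $g\neq1$ in $G$ has codimension at least $p^{r-2}/2$.
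\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $I$, $F$ and $v$ be as in Definition~\ref{def.thin}, and let $B$ be generated by $I$ and $v$. Evaluation at $1\in G$ in the factor indexed by $B$ is a $B$-equivariant map $Y\to P$. It sends the connected set $F$ to one of the $p$ points of $P^I$, and $v$ moves that point. So $vF\neq F$.
\vskip .1cm
(ii) Consider the spectral sequence of $H^*(BV;\F_p)$-modules
\[ E_2^{i,j}=H^i\bigl(V;H^j(Y;\F_p)\bigr)\Longrightarrow H^{i+j}_V(Y;\F_p). \]
The group $H^j(Y;\F_p)$ has a basis of monomials in the hyperplane classes of the factors, and $V$ permutes this basis. A non-constant monomial fixed by $V$ involves every variable in some $V$-orbit of $\Omega$, so it has degree at least $2p^{r-2}$. By Shapiro's lemma, for $0<j<2p^{r-2}$ the row $E_2^{*,j}$ is a direct sum of modules $H^*(BV';\F_p)$ with $V'$ a proper subgroup of $V$. Such a row, and each of its subquotients, is annihilated by
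\[ \varepsilon=\prod_{0\ne x\in H^1(BV;\F_p)}\beta x. \]
On the other hand, multiplication by $\varepsilon$ is injective on $H^*(BV;\F_p)$. By induction on $j$, for $0<j<2p^{r-2}$ we have $E_{j+1}^{*,0}=H^*(BV;\F_p)$, and the differential $d_{j+1}:E_{j+1}^{*,j}\to E_{j+1}^{*,0}$ is zero. These are the only differentials that can hit the bottom row in degrees at most $2p^{r-2}$.
\vskip .1cm
(iii) Group the factors of $Y$ according to the cycles of $g$ on $\Omega$. A cycle of length at least two contributes at most $\dim P$ to the dimension of the fixed locus. If $g$ fixes the coset $B\gamma$, then it acts on that factor through the non-trivial element $\gamma g\gamma^{-1}$ of $B$, and so has only finitely many fixed points there. Hence $\dim Y^g\le\frac12\dim Y$. Finally $\dim Y\ge|\Omega|\ge p^{r-2}$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{unirational}.}
Choose $s$ so that $p^{r-2}>2\delta(m)$, and let $X$ be a model of $Y/G$ containing $Y^0/G$, where $Y^0$ is the free locus. It is unirational because $Y$ is rational. Statements (ii) and (iii) follow from Propositions~\ref{criterion} and~\ref{properties.Y}.

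The group $\Br(X)$ injects into $\Br(Y^0/G)$. The complement of $Y^0$ in $Y$ has codimension at least two. Hence the units on $Y^0$ are constant, $\Pic(Y^0)=\Z^\Omega$, and by purity $\Br(Y^0)=\Br(Y)=0$. The Hochschild--Serre spectral sequence gives an exact sequence
\[ H^2(G;\C^\times)\longrightarrow\Br(Y^0/G)\longrightarrow H^1(G;\Z^\Omega). \]
The last term is zero because $\Z^\Omega$ is a permutation module. The prime-to-$p$ part of the first term injects into $H^2(H;\C^\times)$, which is zero because $H$ is cyclic. The $p$-primary part injects into $H^2(V;\C^\times)^H\cong(\Lambda^2V^*)^H$.

The characters of $H$ on $\Lambda^2V\otimes\overline\F_p$ are of the form $h\mapsto h^{p^i+p^j}$ with $0\le i,j<m$. For $i\neq j$ we have $0<p^i+p^j<|H|$, since $m\ge3$. For $i=j$, the order $|H|$ does not divide $2p^i$, since it is prime to $p$ and greater than $2$. So none of these characters is trivial, and $\Br(X)=0$. The torsion subgroup of $H^3(X;\Z)$ is a quotient of $\Br(X)$. \qed

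\vskip .2cm
This answers the question of the Introduction.

\begin{corollary}\label{answer}
Let $X$ be as in Theorem~\ref{unirational}.
\begin{enumerate}[\rm(i)]
\item No smooth projective variety stably birational to $X$ is homotopy equivalent to a smooth projective stably rational, or retract rational, variety.
\item More generally, consider the equivalence relation on smooth projective varieties generated by stable birational equivalence and homotopy equivalence. Then $X$ is not equivalent to any retract rational variety, and the unirational varieties with trivial Brauer group fall into infinitely many classes.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, the groups $M^n_E(-;\Z)$ are constant on equivalence classes and vanish on retract rational varieties. On a given variety they vanish for all sufficiently large $n$, whereas $m$ is arbitrary in Theorem~\ref{unirational}.
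\end{proof}

The same construction shows that Theorem~\ref{main}(iv) has no counterpart for unirational varieties.

\begin{corollary}\label{no.identities}
Let $m\ge2$, and assume that $p$ is odd or $m$ is even. If a homogeneous Steenrod operation $\theta$ vanishes on $H^m(X;\F_p)$ for all smooth projective unirational $X$, then it vanishes on $H^m(K;\F_p)$ for all spaces $K$.
\end{corollary}

\begin{proof}
Suppose not. By Theorem~\ref{main}(iv), $\theta$ involves some $Q_F$ with $|F|\in\{m-1,m\}$. Proposition~\ref{detect} then gives $\theta(x_1\cdots x_m)\neq0$.

Take $G=V$ elementary abelian of large rank in \eqref{def.Y}. The proof of Proposition~\ref{properties.Y} applies unchanged. By Proposition~\ref{extension}, the class $x_1\cdots x_m$ extends from $Y^0/V$ to a class $u$ on a model of $Y/V$. By parts (ii) and (iii) of Proposition~\ref{properties.Y}, the restriction of $\theta u$ to $Y^0/V$ is non-zero. This is a contradiction.
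\end{proof}

The \emph{advantage} of this construction is that its varieties are unirational. Its \emph{disadvantage} is that $Y$ has a great deal of cohomology in low degrees, and we do not know whether the invariants in degrees strictly between $2$ and $m$ vanish.

\subsection{\bf Quotients of Fano complete intersections}
Godeaux and Serre cut a projective space by enough invariant equations to remove all the fixed points. We use one equation fewer. The fixed points of $V$ are then isolated and the complete intersection is Fano.

\begin{theorem}\label{rc}
For every prime $p$ and every $m\ge3$ there is a smooth projective rationally connected variety $X$ that satisfies {\rm(ii)} and {\rm(iii)} of Theorem~\ref{unirational} and has the following further property. For every prime $\ell$ and every $0<i<m$, each class in $H^i(X;\F_\ell)$ vanishes on a non-empty Zariski open subset. In particular, all the groups $M^i_E(X;\F_\ell)$ with $0<i<m$ are zero.
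\end{theorem}

\begin{proof}
Let $V=V_0$ and $G=V\rtimes H$. Let $T$ be a finite set with a free action of $H$, of large cardinality $c$. Put $J=\operatorname{Hom}(V,\C^\times)\times T$, so that $|J|=cp^m$ and $H$ acts freely on $J$. The group $G$ acts on $W=\C^J$: an element $v\in V$ multiplies the coordinate indexed by $(\chi,t)$ by $\chi(v)$, and $H$ permutes the coordinates.

Choose a faithful character $\iota:H\to\C^\times$ and distinct numbers $a_j\in\C^\times$, for $j\in J$, with $a_{hj}=\iota(h)a_j$. Put $e=cp^{m-1}-1$ and
\[ Y=\Bigl\{\,z\in\PP(W)\ \Big|\ \sum_{j\in J}a_j^kz_j^p=0\ \text{ for }0\le k<e\,\Bigr\}. \]
Each equation is invariant under $V$ and semi-invariant under $H$, so $G$ acts on $Y$.

Any $e$ columns of the matrix $(a_j^k)$ are linearly independent. Hence every point of $Y$ has at least $e+1$ non-zero coordinates, and the Jacobian matrix has rank $e$ there. So $Y$ is a smooth complete intersection of dimension $d=(1-1/p)|J|$, with canonical bundle $\mathcal O(pe-|J|)=\mathcal O(-p)$. It is therefore rationally connected \cite{KMM}, and so is every model of $Y/G$.
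\vskip .1cm
We check the conditions of Proposition~\ref{criterion}. An eigenspace of $v\ne0$ in $W$ is spanned by exactly $e+1$ coordinates. On it, the equations determine the vector $(z_j^p)$ up to a scalar. So $v$ has finitely many fixed points on $Y$, and at each of them all $e+1$ of these coordinates are non-zero. If $v'\in V$ also fixes such a point, then $\chi\mapsto\chi(v')$ is constant on a coset of the annihilator of $v$, so $v'$ is a multiple of $v$. This proves (a).

By the Lefschetz hyperplane theorem and the projective bundle formula, for any subgroup $G'\subseteq G$ and any prime $\ell$,
\begin{equation}\label{lefschetz}
H^i_{G'}(Y;\F_\ell)=\bigoplus_{k\ge0}H^{i-2k}(BG';\F_\ell)\,\eta^k\qquad(i<d),
\end{equation}
where $\eta$ is the equivariant first Chern class of $\mathcal O(1)$. This proves (b) for large $c$.

An element of $G\setminus V$ acts on $W$ by a monomial matrix whose cycles all have the same length $k\ge2$, prime to $p$. Its eigenspaces have dimension at most $|J|/k$. Since $1/p+1/k\le5/6$, its fixed locus in $Y$ has codimension at least $|J|/6$. This proves (c) for large $c$.
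\vskip .1cm
Now let $X$ be a model of $Y/G$ containing $Y^0/G$, and let $u\in H^i(X;\F_\ell)$ with $0<i<m$. A smooth projective rationally connected variety is simply connected, so we may assume $i\ge2$. By (c), the formula \eqref{lefschetz} with $G'=G$ also computes $H^i(Y^0/G;\F_\ell)$. Multiples of first Chern classes of algebraic line bundles vanish on a Zariski open set. So it suffices to treat a class coming from $H^i(BG;\F_\ell)$.

If $\ell\neq p$, this group is $H^i(BH;\F_\ell)$. Since $H$ is cyclic and $i\ge2$, it consists of multiples of the first Chern class of a character.

If $\ell=p$, the restriction of the class to $BV$ is $H$-invariant. The quotient of $H^*(BV;\F_p)$ by the ideal $(y_1,\dots,y_m)$ is $\Lambda^*V^*$, so by \eqref{no.invariants} the restriction lies in this ideal. The $y_j$ are first Chern classes of characters. Hence the class vanishes on a non-empty $H$-stable Zariski open subset of $Y^0/V$. Since $|H|$ is prime to $p$, the transfer shows that it vanishes on the image of that subset in $Y^0/G$.

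The last assertion follows from Proposition~\ref{generic}, applied at the prime $\ell$.
\end{proof}

The \emph{advantage} of this construction is that it controls all lower degrees. Its \emph{disadvantage} is that we do not know whether the varieties are unirational.

\begin{remark}
Two further limitations should be noted. For $p=2$ and $m$ odd, both constructions realize only the integral invariants, because the class $x_1\cdots x_m$ then fails the hypothesis of Proposition~\ref{extension}. Also, Theorem~\ref{main}(iv) concerns Steenrod operations on mod $p$ classes. It does not exclude further obstructions from higher order operations or from generalized cohomology theories.
\end{remark}

\section{\bf Appendix: Comparison with unramified cohomology}

Proposition~\ref{gysin} is elementary, but applies only to classes pushed forward from smooth varieties. The norm residue theorem gives the following stronger form, which we used only for the last assertion of Theorem~\ref{rc}. The argument is the one used by Tezuka and Yagita \cite{TY}, and we include it for completeness.

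\begin{proposition}\label{generic}
Let $X$ be a smooth connected variety, and let $u\in H^m(X;\F_p)$, with $m\ge1$, vanish on a non-empty Zariski open subset. Then $Q_Eu=0$ whenever $|E|\ge m-1$.
\end{proposition}

\begin{proof}
Write $H^{a,b}(X)$ for motivic cohomology with coefficients in $\F_p$, and $\mathcal H^m$ for the Zariski sheaf associated with $H^m(-;\F_p)$. The Beilinson--Lichtenbaum form of the norm residue theorem \cite{V11} gives an exact sequence
\[ H^{m,m-1}(X)\longrightarrow H^m(X;\F_p)\longrightarrow H^0(X,\mathcal H^m). \]
A section of $\mathcal H^m$ is determined by its value at the generic point \cite{BlO}. Hence $u$ is the realization of a class $\tilde u\in H^{m,m-1}(X)$.

The motivic operation $Q_i$ has bidegree $(2p^i-1,p^i-1)$ and realizes to the topological one: see \cite{V03} and \cite{V10}. So $Q_E\tilde u$ lies in a group $H^{a,b}(X)$ with $a-2b=|E|+2-m\ge1$. Such groups vanish for smooth $X$.
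\end{proof}

\begin{corollary}
Let $X$ be as in Theorem~\ref{unirational} or Theorem~\ref{rc}, with $p$ odd or $m$ even. Then $H^m_{nr}(X',\F_p)\neq0$ for every smooth projective variety $X'$ that is equivalent to $X$ in the sense of Corollary~\ref{answer}(ii).
\end{corollary}

\begin{proof}
By Theorem~\ref{main} there is a class $u\in H^m(X';\F_p)$ with $Q_0\cdots Q_{m-1}u\neq0$. By Proposition~\ref{generic}, its image in $H^m_{nr}(X',\F_p)=H^0(X',\mathcal H^m)$ is non-zero.
\end{proof}

\end{document}
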